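\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\Ubar}{\overline{U}}
\newcommand{\Fbar}{\overline{F}{}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\Mot}{\mathsf{M}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\res}{res}

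\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{intheorem}{Theorem}

\title{Non-vanishing of boundary cycles in analytic rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a tempered cuspidal representation of level one of $\SO(1,2m)$, in the discrete series at infinity and with smallest weight at least $3/2$. When $L(s,\pi)$ vanishes at the centre, the Beilinson--Bloch conjecture predicts a homologically trivial cycle that is non-zero in the Chow group. We prove that such a cycle exists whenever the zero is simple. It is a combination of toric boundary strata of a Kuga variety. For $m=1$ it follows that the extensions found by Harder in the cohomology of $\mathcal A_2$ do not split motivically, as he conjectured in 1993, for every level one eigenform of analytic rank one.
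\end{abstract}

\section{Introduction}
\label{sec:intro}
Let $\mathcal A_2$ be the moduli space of principally polarised abelian surfaces, with universal family $\mathcal X$. Let $f$ be a cuspidal eigenform of weight $2k$ for $\SL_2(\Z)$ with $k$ odd, so that $L(f,k)=0$. An Eisenstein series built from $f$ gives a class in $H^{2k-1}(\mathcal X^{k-2})$, and with it an extension
\begin{equation}
\label{eq:harder}
0\to M(f)\to \mathsf H_f\to \Q(-k)\to 0
\end{equation}
with coefficients in the Hecke field, where $M(f)$ is the motive of $f$. We say that it \emph{splits motivically} if a generator of the quotient lifts to the class of an element of the higher Chow group $\CH^k(\mathcal X^{k-2},1)$. The obstruction is a homologically trivial cycle on the boundary of a compactification.

On a modular curve such cycles are torsion, by the theorem of Manin and Drinfeld. Harder \cite{Harder93} observed that their argument breaks down here, because the Saito--Kurokawa lift of $f$ has the same Hecke eigenvalues as the Eisenstein series. He conjectured that \eqref{eq:harder} does not split. He also found $L'(f,k)$ in the constant term of the Eisenstein series and proposed to read it as a height, in the sense of \cite{Scholl}. The conjecture is recorded in \cite[Remark~2.3]{Petersen}. For $2k=18$ the extension was recently identified with the Abel--Jacobi class of an explicit cycle \cite{CKPPPS}; that paper leaves the splitting open and reports unverified computations at the prime $19$.

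Behind Harder's conjecture lies that of Beilinson and Bloch \cite{Beilinson,Bloch84}, by which a central zero of an $L$-function should come from a non-torsion homologically trivial cycle. For simple zeros, such cycles have been found among Heegner points and Heegner cycles \cite{GZ,Zhang}, and among special cycles on unitary Shimura varieties, for conjugate self-dual representations over CM fields that satisfy certain local conditions \cite{LiLiu}; see also \cite{Liu}. Deformations of Saito--Kurokawa lifts give classes in Selmer groups \cite{SU}, but no cycles.

We show that the boundary supplies such cycles, for $L$-functions over $\Q$ of arbitrarily large degree. Let $L_0$ be an even lattice of signature $(1,2m)$ and determinant $\pm2$, with $m\geq1$. These exist exactly when $m\equiv0,1\pmod 4$. Let $\pi$ be a cuspidal automorphic representation of $\SO(L_0)$ with the following property.
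\begin{itemize}
\item[$(*)$] The representation $\pi$ is unramified and tempered at every prime, and $\pi_\infty$ is the discrete series with Harish-Chandra parameter $\lambda_1>\dots>\lambda_m\geq\frac32$.
\end{itemize}
Write $L(s,\pi)$ for its standard $L$-function, an Euler product of degree $2m$ with centre $\frac12$. We will attach to $\pi$ an Eisenstein class $e_\pi\in H^{2r-1}(Y)_\C$, where $Y$ is an abelian scheme over a Shimura variety for $\SO(2,2m+1)$. Its residue on a toroidal compactification $\Ybar$ is the class of a linear combination $Z_\pi$ of toric boundary strata.

\begin{intheorem}[Theorem~\ref{thm:main}]
\label{inthm:main}
Let $\pi$ satisfy $(*)$, and suppose that $L(s,\pi)$ has a simple zero at $s=\frac12$. Then $Z_\pi$ is homologically trivial, and is non-zero in $\CH^r(\Ybar)_\C$.
\end{intheorem}

Through Arthur's classification this applies to the self-dual regular algebraic cuspidal representations of $\PGL_{2m}$ of level one, for $m\equiv 0,1\pmod 4$ and weights different from $\pm\frac12$ (Corollary~\ref{cor:gl}). Examples are the symmetric powers $\Sym^{8j+1}f$ of the forms $f$ above, which all have root number $-1$. The case $m=1$ is Harder's.

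\begin{intheorem}[Corollary~\ref{cor:harder}]
\label{inthm:harder}
If $L'(f,k)\neq0$, then \eqref{eq:harder} does not split motivically. For every odd $k\geq9$ there is such an eigenform $f$.
\end{intheorem}

These are statements about Chow groups in level one. We do not prove that the Hodge or $\ell$-adic realisation of \eqref{eq:harder} is non-split, and we do not treat higher level. The Hecke eigenvalues of $e_\pi$ are those of $L(s,\pi)\zeta(s+\frac12)\zeta(s-\frac12)$. For $m>1$ the pure cohomology with these eigenvalues is expected to come from the motive of $\pi$, but we neither prove nor use this.

The proof does not need a global height pairing. If $Z_\pi$ were zero, then $e_\pi$ would come from a higher Chow cycle, which behaves like a modular unit. We define an analogue of the logarithm of the leading coefficient of its $q$-expansion. A difference operator at an auxiliary prime $p$ removes the pole, and shows that this quantity is the logarithm of a $p$-unit. Taking both $p=3$ and $p=5$ forces it to vanish. On the other hand, following Harder's idea, it is a non-zero multiple of $L'(\frac12,\pi)$.

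Section~\ref{sec:definitions} introduces the varieties and the facts that we quote about them. Section~\ref{sec:eisenstein} constructs the Eisenstein form and computes its constant term. Section~\ref{sec:values} contains the heart of the argument, namely that $e_\pi$ is not motivic. Theorems~\ref{inthm:main} and~\ref{inthm:harder} are deduced in Section~\ref{sec:nonvanishing}.

\section{Definitions}
\label{sec:definitions}
Cohomology and Chow groups have rational coefficients unless we indicate otherwise, and we drop powers of $2\pi i$ from cycle classes. Throughout, $N$ is a divisor of $15$ and $p\in\{3,5\}$. We fix $\pi$ as in Theorem~\ref{inthm:main}.

\begin{definition}
Let $L=L_0\oplus\Z\ell\oplus\Z\ell'$, where $\ell,\ell'$ are isotropic and $(\ell,\ell')=1$. Let $G=\SO(L)$, and let $P$ be the stabiliser of the line through $\ell$, with Levi subgroup $\mathbb G_m\times\SO(L_0)$. The symmetric domain of $G$ is
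\[
\Dcal=\{\tau=x+iy : x\in L_{0,\R},\ y\in\mathcal C\},
\]
where $\mathcal C$ is a component of $\{(y,y)>0\}$. We put $\rho=\sqrt{(y,y)}$. We write $\Gamma=\Spin(L)(\Z)$, and let $\Gamma_P\subset\Gamma_0(N)$ be the stabilisers in $\Gamma$ of $\Z\ell$ and of its reduction modulo $N$.
\end{definition}

The unipotent radical of $P$ acts on $\Dcal$ by real translations, and $t\in\mathbb G_m$ acts by $\tau\mapsto t\tau$. The groups $G$ and $\SO(L_0)$ are reductive over $\Z$, and have class number one by strong approximation. So we may read automorphic forms on $\Dcal$, and $\Gamma$ has a single zero-dimensional cusp.

\begin{definition}
Put $\mu_i=\lambda_i-(m+\frac32-i)$, and
\[
w=\mu_1+\dots+\mu_m,\qquad r=m+1+w.
\]
Let $V\subset L_\Q^{\otimes w}$ be the irreducible representation of $G$ of highest weight $(\mu_1,\dots,\mu_m,0)$. Fix a module $X$ over the even Clifford algebra $C^+(L)$, free of finite rank over $\Z$, and a $\GSpin(L)$-equivariant embedding $V(-w)\subset\bigwedge^{2w}X_\Q^*$. The \emph{Kuga variety} of level $N$ is the abelian scheme
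\[
Y_N=(\Gamma_0(N)\ltimes X)\backslash(\Dcal\times X_\R)\longrightarrow S_N=\Gamma_0(N)\backslash\Dcal .
\]
We abbreviate $Y=Y_1$.
\end{definition}

One may take $X=C^+(L)^{2w}$, which gives a power of the Kuga--Satake abelian scheme. The stack $Y_N$ is the quotient, by a finite group, of the smooth variety attached to the principal congruence subgroup of level $\max(N,3)$. Every construction below is made equivariantly on this cover, after which we take invariants.

We view $\bigwedge^{2w}X^*_\C$ as constant forms on $X_\R$, so that $V$-valued forms on $S_N$ become forms on $Y_N$. The leaves $\Dcal\times\{v\}$ are complex submanifolds. Hence an $(a,b)$-form with values in the Hodge piece $V^{0,0}$ has type $(a+w,b+w)$ on $Y_N$. Types, and the operators $\partial,\dbar$ and $d^c=i(\dbar-\partial)$, always refer to $Y_N$.

\begin{definition}
Let $\infty$ be the cusp of the Baily--Borel compactification $S_N^*$ defined by $P$. We denote by $U\subset Y_N$ the preimage of a small standard neighbourhood of $\infty$.
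\end{definition}

Thus $U$ is the quotient by $\Gamma_P\ltimes X$ of the set $\{y\in\mathcal C_0\}$, where $\mathcal C_0\subset\mathcal C$ is open, convex and stable under scaling by $t\geq1$ \cite{AMRT}. In particular we may take the same $U$ for all $N$. The idempotents $\ell\ell'$ and $\ell'\ell$ of $C^+(L)$ give a decomposition $X=X'\oplus X''$. The fibre over $\tau$ is $X'_\C/(X'+\tau X'')$, with periods depending linearly on $\tau$. For $p\nmid N$, the element $p\,\ell\ell'+\ell'\ell$ of $\GSpin(L)(\Q)$ has spinor norm $p$ and defines an algebraic map
\[
[p]\colon Y_{Np}\to Y_N,\qquad (\tau,z)\mapsto(p\tau,pz)\quad(z\in X'_\C).
\]
It sends $U$ into $U$. We omit the natural projection $Y_{Np}\to Y_N$ from the notation.

\begin{proposition}[\cite{AMRT}, {\cite[Chapters~6, 9 and~12]{Pink}}]
\label{prop:toroidal}
There is a smooth projective toroidal compactification $\Ybar_N\to S_N^*$ of $Y_N$ over $\overline\Q$, whose boundary $D$ has simple normal crossings, with the following properties.
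\begin{enumerate}
\item The fibre $B$ over $\infty$ is a union of components of $D$.
\item The closed strata of $D$ that lie in $B$ are smooth complete toric varieties, and the open strata in $B$ are their torus orbits.
\item The map $[p]\colon U\to U$ extends to the corresponding neighbourhood $\Ubar$ of $B$, and raises the toric coordinates to the $p$-th power.
\end{enumerate}
\end{proposition}

The first property is arranged by a barycentric subdivision. The third holds because multiplication by $p$ preserves every cone. We write $A$ for the union of the components of $D$ that are not in $B$. Then
\[
H^*(Y_N,U)=H^*(\Ybar_N\setminus A,\,B\setminus A),
\]
and the Hodge filtration on this group is computed by $\Omega^\bullet(\log D)(-B)$. The group $H^*(U)$ is the stalk at $\infty$ of the direct image of $\Q_{Y_N}$ on $S_N^*$. So the long exact sequence of the pair $(Y_N,U)$ is a sequence of mixed Hodge structures, and it is functorial for $[p]$ and for the projections \cite{Saito,PS}.

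The next statement is where we need $L$ to have good reduction everywhere.

\begin{proposition}
\label{prop:unramified}
The variety $Y_p$ and the cusp $\infty$ are defined over a number field unramified outside $p$. The inertia groups at all primes $q\neq p$ act trivially on $H^*(Y_p,U;\Q_p)$.
\end{proposition}
\begin{proof}
We use the canonical model for $\GSpin(L)$ of level $p$. It is of Hodge type and the level is hyperspecial at $q$. It therefore has a smooth model over $\Z_{(q)}$ \cite{Kisin,KMP}, with a smooth proper toroidal compactification whose boundary has relative normal crossings \cite{MP}. The closed strata are smooth and proper, so inertia at $q$ fixes their geometric components. This gives the first claim.

On the generic fibre, the direct image of $\Q_p$ under the abelian scheme is the direct sum of its shifted cohomology sheaves. These are automorphic, and so extend to lisse sheaves $\mathcal F$ on the model. They are tamely ramified along the boundary, whose generic points have characteristic zero. If $j$ is the open immersion, then $Rj_*\mathcal F$ commutes with base change and is lisse along each stratum \cite[Th.\ finitude, Appendice]{SGA}. The group in question is a sum of cohomology groups of the complexes obtained from $Rj_*\mathcal F$ by replacing the stalks over $\infty$ by zero. Those complexes are locally acyclic, so their cohomology is unramified.
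\end{proof}

\begin{definition}
In local coordinates with $D=\{t_1\cdots t_n=0\}$, write a smooth form on $Y_N$ in terms of $dt_i/t_i$ for $i\leq n$, of $dt_i$ for $i>n$, and of their conjugates. Consider its coefficients and all their derivatives along the dual vector fields. The form is \emph{slowly increasing} if each of them is locally $O\bigl((1+\sum_{i\le n}|\log|t_i||)^c\bigr)$ for some $c\in\Z$. It is \emph{rapidly decreasing} if this holds for every $c\in\Z$.
\end{definition}

\begin{proposition}[\cite{HP}, {\cite[\S2]{Harris}}, {\cite[\S3.8]{HZ}}]
\label{prop:dolbeault}
The slowly increasing forms of type $(a,\bullet)$ are a fine resolution of $\Omega^a(\log D)$. The rapidly decreasing ones are a fine resolution of $\Omega^a(\log D)(-D)$.
\end{proposition}

In particular the two de Rham complexes compute cohomology and compactly supported cohomology, and integration gives the Poincar\'e pairing. A toric chart is covered by finitely many Siegel sets, and on it the invariant frames and the logarithmic frames are related by matrices of polynomial growth in the $\log|t_i|$. So automorphic forms give slowly increasing forms, and rapid decay on Siegel sets gives rapidly decreasing forms.

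\section{The constant term of the Eisenstein series}
\label{sec:eisenstein}
Fix $y_0\in\mathcal C$ and put $T=y_0^\perp\subset L_{0,\R}$. Let $G^+$ be the identity component of $G(\R)$, let $K=\SO(2)\times\SO(2m+1)$ be the stabiliser of $iy_0$, and let $\pfrak$ be the complexified tangent space there. The Levi subgroup of $P\cap G^+$ is $\R_{>0}\times\SO(L_0)(\R)$, and it meets $K$ in $\mathrm O(T)$. Let $I(s)$ be the normalised induction of $t^s\otimes\pi_\infty$ to $G^+$, and consider the complex
\[
\Omega(s)=\Hom_K\Bigl(\bigwedge\nolimits^\bullet\pfrak,\ I(s)\otimes V\Bigr)=\Bigl(\pi_\infty\otimes\bigwedge\nolimits^\bullet\pfrak^*\otimes V\Bigr)^{\mathrm O(T)}.
\]
A vector in the finite part of $\pi$ realises $\Omega(s)$ as a complex of $V$-valued forms on $\Dcal$. These are invariant under real translations, and $t\in\R_{>0}$ multiplies them by $t^{s+m+1/2}$. We use the spherical vector, so that they are $\Gamma_P$-invariant. We write $\langle\ ,\ \rangle$ for the invariant pairing on $V$.

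\begin{lemma}
\label{lem:beta}
There is a form $\beta\in\Omega^{2m}(-\frac12)$ of type $(r-1,r-1)$ with the following properties.
\begin{enumerate}
\item The space $\Omega^{2m}(s)$ is spanned by $\beta_s=\rho^{s+1/2}\beta$.
\item We have $\partial\beta=\dbar\beta=0$ and $\partial\dbar\rho\wedge\beta=0$.
\item The form $\langle\beta\wedge\bar\beta\rangle\wedge d^c\rho$ is the pullback, under $x+iy\mapsto x+iy/\rho$, of a top form on $\Sigma=\Gamma_P\backslash\{\rho=1\}$ whose integral is finite and non-zero.
\item We have $[p]^*\beta=p^{r-1}\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\kappa=(\mu_1+2,\dots,\mu_m+2)$. The lowest $\mathrm O(T)$-type $\sigma$ of $\pi_\infty$ is induced from the representation of $\SO(T)$ of highest weight $\kappa$, and it occurs once. Every other type is induced from a highest weight $\kappa'\neq\kappa$ with $\kappa'_i\geq\kappa_i$ for all $i$, since the positive non-compact roots are the standard basis vectors \cite[Theorem~5.3]{VZ}.

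Under $\SO(T)$ we have $\pfrak^*=(T_\C\oplus\C\,\partial\rho)\oplus(T_\C\oplus\C\,\dbar\rho)$. The coordinates of a weight of $\bigwedge^\bullet T_\C$ sum to at most $m$, with equality only for $(1,\dots,1)$, which occurs once, in degree $m$. The coordinates of a weight of $V$ sum to at most $w$, and $(\mu_1,\dots,\mu_m)$ occurs once, inside $V^{0,0}$. So $\sigma$ is the only type of $\pi_\infty$ in $\bigwedge^\bullet\pfrak^*\otimes V$, and it occurs four times. It follows that $\Omega(s)$ has a basis
\begin{equation}
\label{eq:basis}
\alpha_s,\qquad\partial\log\rho\wedge\alpha_s,\qquad\dbar\log\rho\wedge\alpha_s,\qquad\partial\log\rho\wedge\dbar\log\rho\wedge\alpha_s,
\end{equation}
where $\alpha_s=\rho^s\alpha_0$ takes values in $\bigwedge^mT_\C\otimes\bigwedge^mT_\C\otimes V^{0,0}$.

The function $\rho$ is homogeneous of degree one in $y$, so its Hessian vanishes on the radial direction. Hence $\rho^{-1}\partial\dbar\rho\wedge\alpha_s$ is an element of $\Omega^{2m+2}(s)$ that involves neither $\partial\rho$ nor $\dbar\rho$. By \eqref{eq:basis} it is zero. Next write
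\[
d\alpha_0=(c\,\partial\log\rho+c'\,\dbar\log\rho)\wedge\alpha_0 .
\]
Applying $d$ gives $(c-c')\,\partial\log\rho\wedge\dbar\log\rho\wedge\alpha_0=0$. So $c=c'$, and $\alpha_{-c}$ is closed. The constant $c$ depends only on $\pi_\infty$, which is isomorphic to its complex conjugate, so $c$ is real.

The wedge pairing on $\bigwedge^mT_\C\otimes\bigwedge^mT_\C\otimes V$ is non-degenerate and $\mathrm O(T)$-invariant, and $\sigma$ occurs once in this space. By Schur's lemma, $\langle\alpha_s\wedge\bar\alpha_s\rangle$ is a non-zero constant times $|\alpha_s|^2$ times the volume form of $T\oplus iT$. Counting degrees of homogeneity, we find for real $s$ that
\[
\langle\alpha_s\wedge\bar\alpha_s\rangle\wedge d^c\rho=\rho^{2s+1}\,\varphi(y/\rho)\,dx\wedge\mathrm{vol}(y/\rho).
\]
Here $dx$ is Lebesgue measure, $\mathrm{vol}$ is the hyperbolic volume form, and $\varphi$ is a non-zero constant times the squared norm of a non-zero vector-valued cusp form. For $s=-c$ the left side is closed, which forces $2s+1=0$. So $\beta=\alpha_{-1/2}$ is closed. As it has pure type, we obtain the first three properties. For the last one, the scaling by $p$ contributes $p^m$ and the twist in $V(-w)$ contributes $p^w$.
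\end{proof}

Since $\pi_\infty$ is tempered, the standard intertwining operator $I(s)\to I(-s)$ converges for $\operatorname{Re}s>0$. By Lemma~\ref{lem:beta} it sends $\beta_s$ to $c_\infty(s)\beta_{-s}$ for a holomorphic function $c_\infty$.

\begin{lemma}
\label{lem:arch}
We have $c_\infty(\frac12)\neq0$.
\end{lemma}
\begin{proof}
Write $K$-types as $(n,\nu)$, with $n\in\Z$ and $\nu$ a highest weight of $\SO(2m+1)$. By Frobenius reciprocity and the interlacing rule, every $K$-type of $I(s)$ has $\nu_i\geq\kappa_i$ for all $i$, and $(0,\kappa)$ occurs once. So $(0,\kappa)$ is the lowest $K$-type. It also occurs in $\bigwedge^{2m}\pfrak\otimes V$, as a Cartan product. Since $\Omega^{2m}(s)$ is a line, $\beta_s$ takes its values in this $K$-type. The image of the intertwining operator at $s=\frac12$ is the Langlands quotient, which contains every lowest $K$-type by a theorem of Vogan \cite[Chapter~XV]{Knapp}.
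\end{proof}

For $\operatorname{Re}s$ large we define
\[
E_N(s)=\sum_{\gamma\in\Gamma_P\backslash\Gamma_0(N)}\gamma^*\beta_s .
\]
This series continues meromorphically to $\C$ \cite[Chapter~IV]{MW}.

\begin{proposition}
\label{prop:eisenstein}
The series $E_N(s)$ is holomorphic at $s=\frac12$. Its value $E_N$ is a slowly increasing form of type $(r-1,r-1)$ on $Y_N$, and the following hold.
\begin{enumerate}
\item We have $\partial\dbar E_N=0$.
\item The forms $\partial E_N$ and $\dbar E_N$ are rapidly decreasing on $\Ybar_N\setminus B$. The forms $\partial(E_N-\rho\beta)$ and $\dbar(E_N-\rho\beta)$ are rapidly decreasing on $\Ubar$.
\item The form $E_1-\rho\beta-C\beta$ is rapidly decreasing on $\Ubar$, where
\[
C=c_\infty(\tfrac12)\,\frac{L'(\frac12,\pi)}{2\,L(\frac32,\pi)\,\zeta(2)}\neq0 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
The series is the Eisenstein series of the section that is spherical away from $N$ and is supported on the double coset of the identity at the primes dividing $N$. As $\pi$ is cuspidal, its constant terms vanish along the proper parabolic subgroups that are not conjugate to $P$. The constant term along $P$ is the sum of the section and its image under the global intertwining operator. By the formula of Gindikin--Karpelevich and Langlands \cite{Langlands}, that operator is
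\[
\frac{L^N(s,\pi)\,\zeta^N(2s)}{L^N(s+1,\pi)\,\zeta^N(2s+1)}
\]
times the local operators at $\infty$ and at the primes dividing $N$. The superscript removes the Euler factors at these primes. By temperedness, the local operators are holomorphic at $s=\frac12$ and the denominator is finite and non-zero there. The zero of $L(s,\pi)$ cancels the pole of $\zeta(2s)$. An Eisenstein series is holomorphic wherever its constant terms are, so $E_N(s)$ is holomorphic at $\frac12$. The same argument applies to each of the forms \eqref{eq:basis}. By Lemma~\ref{lem:beta},
\[
\partial\dbar\beta_s=(s^2-\tfrac14)\,\partial\log\rho\wedge\dbar\log\rho\wedge\beta_s .
\]
Summing over $\gamma$ and continuing to $s=\frac12$ proves the first claim.

At a zero-dimensional cusp, the first summand of the constant term of $E_N$ is $\rho\beta$ if the cusp is $\infty$, and is zero otherwise. The second summand is the realisation of an element of $\Omega^{2m}(-\frac12)$ by some vector in the finite part of $\pi$, so it is killed by $\partial$ and $\dbar$. For $N=1$ it equals $C\beta$, and $C\neq0$ by Lemma~\ref{lem:arch}. Because the other constant terms vanish, $E_N$ is rapidly decreasing over the one-dimensional cusps, and near a zero-dimensional cusp it differs from its constant term by a rapidly decreasing form \cite[I.2.10--I.2.12]{MW}. This proves the other two claims.
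\end{proof}

The form $\beta$ itself is slowly increasing on $\Ubar$. It is rapidly decreasing on $\Ubar\setminus B$, because $\pi$ is cuspidal.

\begin{definition}
The \emph{Eisenstein class} of $\pi$ is
\[
e_\pi=[\partial E_1]=-[\dbar E_1]\in H^{2r-1}(Y)_\C .
\]
\end{definition}

\section{Values at the cusp}
\label{sec:values}
Consider the subspace
\[
\Hcal=F^r\cap\Fbar^r\cap W_{2r}\subset H^{2r-1}(Y)_\C .
\]
It contains the image of the cycle class map $\cl\colon\CH^r(Y,1)_\C\to H^{2r-1}(Y)_\C$. The subspace $W_{2r-1}$ is pure of weight $2r-1$, so
\begin{equation}
\label{eq:injective}
\Hcal\cap W_{2r-1}=0 .
\end{equation}
The goal of this section is the following result.

\begin{theorem}
\label{thm:notmotivic}
The class $e_\pi$ lies in $\Hcal$, but not in the image of $\CH^r(Y,1)_\C$.
\end{theorem}

We will construct a linear map $h$ on $\Hcal$. Section~\ref{subsec:motivic} shows that it kills the motivic classes, and Section~\ref{subsec:eisenstein} computes it on $e_\pi$. The construction rests on the following lemma.

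\begin{lemma}
\label{lem:frobenius}
The groups $H^*(U)$ and $H^*_B(\Ybar)$ have only even weights, and $[p]^*$ acts on $\gr^W_{2j}$ by the scalar $p^j$. The mixed Hodge structure $H^*(U)$ is a direct sum of Tate structures. The space $W_{2r}H^{2r}_B(\Ybar)$ is spanned by classes of closed strata.
\end{lemma}
\begin{proof}
Let $u\colon Y\to\Ybar$ be the inclusion, so that $H^*(U)=H^*(B,Ru_*\Q)$. Its weight spectral sequence comes from the Mayer--Vietoris resolution of $B$ and the canonical filtration of $Ru_*\Q$. The one for $H_B^*(\Ybar)$ comes from the Mayer--Vietoris resolution alone. Both are compatible with the map $[p]$ of $\Ubar$. Their first pages are sums of groups $H^{2a}(\Theta)(-b)$, with $\Theta\subset B$ a closed stratum, and such a group contributes to weight $2(a+b)$. The $p$-th power map of a smooth complete toric variety acts on $H^{2a}$ by $p^a$. Each of the $b$ Tate twists comes from a loop around a component of $D$, and gives another factor $p$. This proves the first claim.

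The operator $[p]^*$ is an endomorphism of the mixed Hodge structure $H^*(U)$, so its eigenspaces split the weight filtration. Finally $W_{2r}H^{2r}_B(\Ybar)$ is the image of the cohomology of the components of $B$, which is spanned by closures of torus orbits.
\end{proof}

Let $R_N$ be the cokernel of $H^{2r-2}(Y_N)\to H^{2r-2}(U)$, so that we have an exact sequence
\[
0\to R_N\to H^{2r-1}(Y_N,U)\to H^{2r-1}(Y_N)\to H^{2r-1}(U).
\]
Let $Q$ be the summand of $R_{15}$ of weight $2r-2$. It is a sum of copies of $\Q(1-r)$, and it is a quotient of every $R_N$.

\begin{definition}
Let $e\in F^r\cap\Fbar^r\subset H^{2r-1}(Y_N)_\C$ restrict to zero on $U$. By strictness it has lifts $e_1\in F^r$ and $e_2\in\Fbar^r$ in $H^{2r-1}(Y_N,U)_\C$. The \emph{value of $e$ at the cusp} is the image $v_N(e)\in Q_\C$ of $e_1-e_2\in R_{N,\C}$.
\end{definition}

This does not depend on the lifts, since $F^rQ_\C=\Fbar^rQ_\C=0$. We now put
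\[
\delta_p=[p]^*-p^r,\qquad c_p=p^{r-1}-p^r .
\]
If $e\in\Hcal$, then $e|_U$ lies in the summand of weight $2r$. So $\delta_pe$ restricts to zero on $U$, by Lemma~\ref{lem:frobenius}.

\begin{lemma}
\label{lem:independent}
For $e\in\Hcal$, the element $h(e)=c_p^{-1}\,v_p(\delta_pe)$ of $Q_\C$ is the same for $p=3$ and $p=5$.
\end{lemma}
\begin{proof}
The operator $\delta_3$ is a morphism from the exact sequence for $Y_5$ to the one for $Y_{15}$, and it acts on $Q$ by $c_3$. Hence $v_{15}(\delta_3\delta_5e)=c_3\,v_5(\delta_5e)$. In the same way $v_{15}(\delta_5\delta_3e)=c_5\,v_3(\delta_3e)$. The operators $\delta_3$ and $\delta_5$ commute.
\end{proof}

\subsection{Motivic case}
\label{subsec:motivic}
Let $\Q^{(p)}\subset\C$ be the largest algebraic extension of $\Q$ that is unramified at all primes $q\neq p$. Let $\Lambda_p\subset\R$ be the $\Q$-span of the numbers $\log|u|$, where $u\in\Q^{(p)}$ is a unit at every prime not above $p$.

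We use Voevodsky's motives with rational coefficients over a number field $\K\subset\C$, together with their Hodge and $p$-adic realisations \cite{Voevodsky,Huber}. We recall the following from \cite[\S1]{DG}. The triangulated subcategory generated by the Tate motives has a $t$-structure, whose heart is the category of mixed Tate motives. Its objects have a weight filtration, compatible with realisations, whose graded pieces are sums of Tate motives. The extensions of $\Q(-r)$ by $\Q(1-r)$ are classified by $u\in\K^\times\otimes\Q$. The Hodge realisation of such an extension has class $\frac1{2\pi i}\log u\in\C/\Q$, and its $p$-adic realisation is given by the Kummer cocycle of $u$.

\begin{proposition}
\label{prop:motivic}
Let $\xi\in\CH^r(Y_p,1)$, and suppose that $e=\cl(\xi)$ restricts to zero on $U$. Then $2\pi i\,v_p(e)\in\Lambda_p\otimes Q$.
\end{proposition}
\begin{proof}
Spreading out and specialising does not change $e$. So we may assume that $\xi$ and all strata are defined over a finite Galois extension $\K$ of $\Q$, and that the tori in $B$ are split over $\K$.

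We first show that $v_p(e)$ is a period of a mixed Tate motive. Define $\Mot_U$ by the distinguished triangle
\[
\Mot_U\to\Mot(Y_p)\to\Mot(\Ybar_p\setminus A,\,B\setminus A)\to\Mot_U[1].
\]
Its cohomology is $H^*(U)$. By the octahedral axiom, $\Mot_U$ is an extension of $\Mot(B\setminus A)$ by $\Mot(\Ybar_p\setminus A,Y_p)[-1]$. By the Mayer--Vietoris and Gysin triangles, both are built from twists and shifts of motives of split tori. So $\Mot_U$ lies in the Tate subcategory.

The element $\xi$ is a morphism $\Mot(Y_p)\to\Q(r)[2r-1]$. The cone $\mathsf C$ of its restriction to $\Mot_U$ again lies in the Tate subcategory. Completing $\xi$ to a morphism of triangles and taking cohomology, we obtain a commutative diagram with exact rows
\[
\begin{array}{ccccccccc}
0&\to&H^{2r-2}(U)&\to&H^{2r-1}(\mathsf C)&\to&\Q(-r)&\to&0\\
&&\downarrow&&\downarrow&&\downarrow{\scriptstyle e}&&\\
0&\to&R_p&\to&H^{2r-1}(Y_p,U)&\to&H^{2r-1}(Y_p)&&
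\end{array}
\]
in both realisations. The top row is exact on the right because $e|_U=0$, and it comes from a sequence of mixed Tate motives.

Choose a line in $\gr^W_{2r}H^{2r-1}(\mathsf C)$ that maps onto $\Q(-r)$, and take its preimage in $W_{2r}$. This is an extension of $\Q(-r)$ by $W_{2r-2}H^{2r-2}(U)$. The latter group maps onto $Q$, and the kernel is a submotive because it contains $W_{2r-4}$. Dividing by this kernel gives an extension of mixed Tate motives
\[
0\to Q\to\mathsf E\to\Q(-r)\to0 .
\]
The map to $Q$ factors through $R_p$, so the realisations of $\mathsf E$ are subquotients of $H^{2r-1}(Y_p,U)$. In a basis $b_1,\dots,b_n$ of $Q$, the class of $\mathsf E$ is $\sum u_j\otimes b_j$ with $u_j\in\K^\times\otimes\Q$. If $e_1\in F^r\mathsf E_\C$ lifts the generator, then $v_p(e)=e_1-\bar e_1$. Hence
\[
2\pi i\,v_p(e)=\pm2\sum_j\log|u_j|\;b_j .
\]

It remains to show that $\log|u_j|\in\Lambda_p$. Let $I_q\subset\Gal(\overline\Q/\Q)$ be an inertia group at a prime $q\neq p$. It acts trivially on $H^{2r-1}(Y_p,U;\Q_p)$ by Proposition~\ref{prop:unramified}. So the Kummer cocycle of $u_j$ vanishes on $I_q\cap\Gal(\overline\Q/\K)$, and $u_j$ has valuation zero above $q$. For the same reason the cocycle is unchanged under conjugation by $I_q$. The Kummer map $\K^\times\otimes\Q\to H^1(\K,\Q_p(1))$ is injective and Galois equivariant, so $I_q$ fixes $u_j$. As this holds for all $I_q$, the element $u_j$ comes from $\K\cap\Q^{(p)}$.
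\end{proof}

\subsection{Eisenstein case}
\label{subsec:eisenstein}
We first explain how to read off the Hodge filtration from differential forms.

\begin{lemma}
\label{lem:hodge}
The slowly increasing forms on $Y_N$ that are rapidly decreasing near $B$ compute $H^*(Y_N,U)_\C$. If such a form is closed and of type $(a,b)$, then its class lies in $F^a\cap\Fbar^b$. The same holds for all slowly increasing forms and $H^*(Y_N)_\C$.
\end{lemma}
\begin{proof}
These forms are the global sections of a complex $\mathcal A^\bullet$ of fine sheaves on $\Ybar_N$, which we filter by type. Let $\mathcal K^\bullet$ be its subcomplex of holomorphic forms. By Proposition~\ref{prop:dolbeault}, applied on stalks, $\mathcal K^\bullet\to\mathcal A^\bullet$ is a filtered quasi-isomorphism. The stalks of $\mathcal K^\bullet$ are those of $\Omega^\bullet(\log D)(-D)$ on $B$, and those of $\Omega^\bullet(\log D)$ elsewhere. So we have an inclusion $\mathcal K^\bullet\subset\Omega^\bullet(\log D)(-B)$ that respects the filtrations. It is a quasi-isomorphism, since it is an equality away from $B$ and both sides have acyclic stalks on $B$. This proves the statement for $F^a$, and complex conjugation gives the one for $\Fbar^b$. For the last claim, replace $B$ by the empty set.
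\end{proof}

Let $\chi$ be a smooth function on $\Ybar_N$ with compact support in $\Ubar$, equal to $1$ near $B$. In terms of forms, the map $H^*(U)\to H^{*+1}(Y_N,U)$ sends the class of a closed slowly increasing form $\alpha$ to that of $d(\chi\alpha)$. We write $\res\colon H^{2r-1}(Y)\to H^{2r}_D(\Ybar)$ for the residue map. Its kernel is $W_{2r-1}$.

\begin{lemma}
\label{lem:residue}
The class $e_\pi$ lies in $\Hcal$. Its residue is the class of a $\C$-linear combination $Z_\pi$ of closed strata of codimension $r$ in $\Ybar$, all contained in $B$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hodge} we have $e_\pi\in F^r\cap\Fbar^r$. The form $\partial E_1$ is rapidly decreasing on $\Ybar\setminus B$, so it defines a lift of $e_\pi$ to $H^{2r-1}(\Ybar\setminus B)_\C$. Let $z\in H^{2r}_B(\Ybar)_\C$ be the residue of this lift. It maps to $\res(e_\pi)$. The closed form $\partial(E_1-\rho\beta)$ is rapidly decreasing on $\Ubar$, so its class extends over $B$. Therefore $z$ is also the residue of $\partial(\rho\beta)$.

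By Lemma~\ref{lem:beta} we have $[p]^*(\rho\beta)=p^r\rho\beta$, so $[p]^*z=p^rz$. Lemma~\ref{lem:frobenius} now shows that $z$ lies in $W_{2r}$ and is a combination of classes of strata. By strictness, $e_\pi\in W_{2r}$.
\end{proof}

\begin{proposition}
\label{prop:value}
We have $h(e_\pi)=C\,[\beta]$, and $[\beta]\neq0$ in $Q_\C$.
\end{proposition}
\begin{proof}
Put $\Phi=\delta_pE_1$, a slowly increasing form on $Y_p$. The operator $\delta_p$ kills $\rho\beta$ and multiplies $\beta$ by $c_p$. So by Proposition~\ref{prop:eisenstein}, the form $\Phi-c_pC\chi\beta$ is rapidly decreasing near $B$. Since $\partial\beta=\dbar\beta=0$, so are $\partial\Phi$ and $\dbar\Phi$. By Lemma~\ref{lem:hodge} we may compute $v_p(\delta_pe_\pi)$ with the lifts $e_1=[\partial\Phi]$ and $e_2=-[\dbar\Phi]$. In $H^{2r-1}(Y_p,U)_\C$ we find
\[
e_1-e_2=[d\Phi]=c_pC\,[d(\chi\beta)].
\]
This proves the formula for $h(e_\pi)$.

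By Lemmas~\ref{lem:beta} and~\ref{lem:frobenius}, the class of $\beta$ lies in the summand of $H^{2r-2}(U)_\C$ of weight $2r-2$. So it remains to show that it does not extend to $Y_{15}$. There is a second copy of $V$ in $\bigwedge^\bullet X^*_\Q$, of complementary degree and dual to the first. We use a prime for the forms on $Y_{15}$ obtained through this copy. Consider
\[
\eta=d\bigl(\chi\,d^c\rho\wedge\bar\beta'\bigr)=d\chi\wedge d^c\rho\wedge\bar\beta'.
\]
This form is closed and rapidly decreasing, with compact support in $\Ubar\setminus B$. It therefore defines a class in $H^*_c(U)_\C$. By Proposition~\ref{prop:eisenstein}, the form $d^c\overline{E}'_{15}$ is closed, and
\[
\chi\,d^c\rho\wedge\bar\beta'-d^c\overline{E}'_{15}
\]
is a primitive of $\eta$ that is rapidly decreasing on all of $\Ybar_{15}$. So the class of $\eta$ vanishes in $H_c^*(Y_{15})_\C$. Consequently it pairs to zero with every class on $U$ that extends to $Y_{15}$.

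On the other hand, $\chi$ goes from $0$ to $1$ along each ray $x+i\R_{>0}y$. Integrating first along the rays, Lemma~\ref{lem:beta} shows that $\int_U\beta\wedge\eta$ is a non-zero multiple of
\[
\int_\Sigma\langle\beta\wedge\bar\beta\rangle\wedge d^c\rho\neq0 .\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:notmotivic}}{Proof of Theorem 4.1}}

\begin{proof}[Proof of Theorem~\ref{thm:notmotivic}]
We claim that $\Lambda_3\cap\Lambda_5=0$. Let $x$ lie in the intersection. For a suitable integer $n>0$, the positive number $\exp(nx)$ has the form $u\bar u$ with $u\in\Q^{(p)}$ a unit away from $p$, both for $p=3$ and for $p=5$. So it lies in $\Q^{(3)}\cap\Q^{(5)}$, which is $\Q$ by Minkowski's theorem. It is also a unit at every prime. Hence it equals $1$, and $x=0$.

Now let $\xi\in\CH^r(Y,1)$. By Proposition~\ref{prop:motivic}, applied to $\delta_3\xi$ and $\delta_5\xi$, and by Lemma~\ref{lem:independent}, we have
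\[
2\pi i\,h(\cl(\xi))\in(\Lambda_3\cap\Lambda_5)\otimes Q=0 .
\]
So the $\C$-linear map $h$ vanishes on the image of $\CH^r(Y,1)_\C$. But $e_\pi\in\Hcal$ by Lemma~\ref{lem:residue}, and $h(e_\pi)\neq0$ by Propositions~\ref{prop:eisenstein} and~\ref{prop:value}.
\end{proof}

\section{Non-vanishing of boundary cycles}
\label{sec:nonvanishing}
We can now pass from $e_\pi$ to its residue. Let $Z_\pi$ be any cycle as in Lemma~\ref{lem:residue}.

\begin{theorem}
\label{thm:main}
Let $\pi$ satisfy $(*)$, and suppose that $L(s,\pi)$ has a simple zero at $s=\frac12$. Then $Z_\pi$ is homologically trivial, and is non-zero in $\CH^r(\Ybar)_\C$. In particular, some integral combination of toric boundary strata is homologically trivial and has infinite order modulo rational equivalence.
\end{theorem}
\begin{proof}
A residue maps to zero in $H^{2r}(\Ybar)$, so $Z_\pi$ is homologically trivial. Suppose that it vanishes in $\CH^r(\Ybar)_\C$. By the localisation sequence \cite{Bloch94}
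\[
\CH^r(Y,1)\to\CH^{r-1}(D)\to\CH^r(\Ybar),
\]
there is a $\xi\in\CH^r(Y,1)_\C$ with $\res(\cl(\xi))=\res(e_\pi)$. Then $\cl(\xi)-e_\pi$ lies in $\Hcal\cap W_{2r-1}$, which is zero by \eqref{eq:injective}. This contradicts Theorem~\ref{thm:notmotivic}. The last claim follows because the space of homologically trivial combinations of strata is defined over $\Q$.
\end{proof}

\begin{corollary}
\label{cor:harder}
Let $f$ be a cuspidal eigenform of weight $2k$ for $\SL_2(\Z)$, with $k$ odd. If $L'(f,k)\neq0$, then \eqref{eq:harder} does not split motivically. For every odd $k\geq9$ there is such an eigenform.
\end{corollary}
\begin{proof}
For $m=1$ we have $\SO(L_0)=\PGL_2$, $\Gamma=\mathrm{Sp}_4(\Z)$ and $C^+(L)=\mathrm M_4(\Z)$. The representation $\pi$ of $f$ satisfies $(*)$ by Deligne's bound, with $\lambda_1=k-\frac12$. So $w=k-2$ and $r=k$. We may take $X=(\Z^4)^{k-2}$, and then $Y=\mathcal X^{k-2}$ and $V(-w)$ is the local system $\mathbb V_{k-2,k-2}$. The space $\gr^W_{2k}H^3(\mathcal A_2,\mathbb V_{k-2,k-2})_\C$ is a sum of Hecke eigenlines indexed by the eigenforms of weight $2k$ \cite{Harder12,Petersen}, and the quotient in \eqref{eq:harder} is the line of $f$. By \eqref{eq:injective} this line is spanned by the image of $e_\pi$, and $e_\pi$ is the only lift of that image to $\Hcal$. A motivic splitting would therefore contradict Theorem~\ref{thm:notmotivic}.

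For the last claim, let $\Delta$ be the discriminant and let $G_4,G_6$ be the elliptic Eisenstein series with constant term $1$. The cusp form $g=\Delta\,G_6\,G_4^{(k-9)/2}$ has weight $2k$, and $g(it)>0$ for $t>1$. Its Mellin transform is $\int_1^\infty g(it)(t^s-t^{2k-s})\,dt/t$, whose derivative at $s=k$ is
\[
2\int_1^\infty g(it)\,t^{k-1}\log t\;dt>0 .
\]
Since $g$ is a combination of eigenforms, one of them has $L'(f,k)\neq0$.
\end{proof}

The final corollary depends on Arthur's endoscopic classification \cite{Arthur}, which we have not used so far.

\begin{corollary}
\label{cor:gl}
Let $m\equiv0,1\pmod4$. Let $\Pi$ be a self-dual cuspidal automorphic representation of $\PGL_{2m}$ over $\Q$ that is unramified at every prime. Suppose that its infinitesimal character is $\{\pm\lambda_i\}$, with $\lambda_1>\dots>\lambda_m\geq\frac32$ in $\frac12+\Z$. Then $L(s,\Pi)=L(s,\pi)$ for some $\pi$ that satisfies $(*)$. If $L(s,\Pi)$ has a simple zero at $s=\frac12$, the cycle $Z_\pi$ is homologically trivial and non-zero.
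\end{corollary}
\begin{proof}
The archimedean parameter of $\Pi$ is a sum of distinct symplectic representations of dimension two, so $\Pi$ is of symplectic type \cite{Arthur}. It is tempered at every prime \cite{Clozel}. The group $\SO(L_0)$ is split at every prime and has discrete series, so Arthur's multiplicity formula holds for it in regular algebraic weight \cite{Taibi}. As $\Pi$ is cuspidal, the formula imposes no sign condition. It gives a discrete automorphic representation $\pi$ with parameter $\Pi$, unramified at every prime and in the discrete series at infinity. This $\pi$ is cuspidal because $\pi_\infty$ is tempered \cite{Wallach}. Now apply Theorem~\ref{thm:main}.
\end{proof}

The symmetric powers mentioned in the introduction are cuspidal automorphic by \cite{NT}. So Corollary~\ref{cor:gl} applies to them as soon as the central derivative is non-zero.

\end{document}
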